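\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Lie}{\mathcal L}
\newcommand{\tM}{\widetilde M}
\newcommand{\fa}{\mathfrak a}
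\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}

\begin{document}
\title[Anosov flows with smooth subbundles]{Transversely symplectic Anosov flows with smooth subbundles: classification and nonalgebraic examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Anosov flow with smooth stable and unstable subbundles has been expected to come from an algebraic model. We decide this question, in every dimension, for transversely symplectic flows.

Up to finite covers, rescaling and canonical time-changes, such a flow is the suspension of a nilmanifold automorphism, a locally symmetric geodesic flow, or a \emph{twisted Tomter flow}. The last is a torus extension of a real hyperbolic geodesic flow whose monodromy is the product of a spinorial representation and a commuting representation of slower growth. No contact, pinching or quasiconformality hypothesis is made. The same list describes, up to orbit equivalence, the flows with smooth weak subbundles, and there is a corresponding theorem for transitive flows that preserve a connection.

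The expectation turns out to be false, starting in dimension seven: there are twisted Tomter flows, with real-analytic subbundles, whose fundamental groups are not commensurable with that of any algebraic Anosov flow.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of main results}
The invariant subbundles of an Anosov flow are rarely smooth, and a series of theorems identifies flows for which they are with algebraic ones. Ghys \cite{Gh87} did this in dimension 3, and Hurder--Katok \cite{HK} and Ghys \cite{Gh92} went on to the weak subbundles of volume-preserving flows. Following work of Kanai \cite{Ka}, Benoist, Foulon and Labourie \cite{BFL} treated contact flows in every dimension. Benoist and Labourie \cite{BL} treated symplectic diffeomorphisms, and hence their suspensions.

All of these flows are \emph{transversely symplectic}, as is every Anosov energy level of a Hamiltonian system. For this class the classification has been known only under further restrictions. Fang \cite{Fa} obtained it in dimension 5. Foulon and Hasselblatt \cite{FH10}, continuing \cite{FH03}, allow any dimension and need only that $E^u\oplus E^s$ be Lipschitz-continuous, but they assume uniform quasiconformality. In each case one finds suspensions and geodesic flows. For these, the differential of the canonical 1-form is either zero or of maximal rank. Algebraic examples of Tomter \cite{To70} show that intermediate ranks occur from dimension 7 on.

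We give the classification without restrictions. The terms are defined in Section~\ref{Sbackground}.

\begin{theorem}\label{Tmain}
For a transversely symplectic $C^\infty$ Anosov flow $\varphi$ on a closed connected manifold the following are equivalent:
\begin{enumerate}
\item $E^u$ and $E^s$ are $C^\infty$.
\item A finite cover of $\varphi$ is $C^\infty$-conjugate to a canonical time-change of a constant rescaling of
\begin{enumerate}
\item[(a)] the suspension of a hyperbolic automorphism of a nilmanifold,
\item[(b)] a locally symmetric geodesic flow, or
\item[(c)] a twisted Tomter flow.
\end{enumerate}
\end{enumerate}
Moreover, the weak subbundles are $C^\infty$ if and only if a finite cover of $\varphi$ is $C^\infty$ orbit equivalent to a flow in \textup{(a)}, \textup{(b)} or \textup{(c)}.
\end{theorem}

The third family is much larger than the algebraic family of Tomter. Its monodromy can involve any finitely generated group of integer matrices (Example~\ref{Equat}), and this destroys algebraicity.

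\begin{theorem}\label{Texotic}
For every $k\ge1$ there is a closed manifold $M$ of dimension $4k+3$ with a real-analytic transversely symplectic Anosov flow such that $E^u$ and $E^s$ are real-analytic and $\pi_1(M)$ is not abstractly commensurable with the fundamental group of any manifold that carries an algebraic Anosov flow. In particular, no finite cover of this flow is orbit equivalent to an algebraic flow.
\end{theorem}

\subsection{Background and terminology}\label{Sbackground}
Smooth means $C^\infty$. Throughout, $\varphi$ is a smooth Anosov flow with generator $X$ on a closed connected manifold $M$, and $TM=\R X\oplus E^u\oplus E^s$ is its invariant splitting. The weak subbundles are $\R X\oplus E^u$ and $\R X\oplus E^s$.

\begin{definition}
The flow is \emph{transversely symplectic} if there is a smooth closed 2-form $\omega$ with kernel $\R X$. The \emph{canonical 1-form} $A$ is given by $A(X)=1$ and $\ker A=E^u\oplus E^s$. A \emph{canonical time-change} is the flow of $X/(1+\alpha(X))$, where $\alpha$ is a smooth closed 1-form with $1+\alpha(X)>0$.

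A flow is \emph{algebraic} if it is the right action on $\Delta\backslash G/K$ of a one-parameter subgroup that commutes with $K$. Here $G$ is a connected Lie group, $K$ a compact subgroup, and $\Delta$ a uniform lattice that acts freely on $G/K$.
\end{definition}

A canonical time-change keeps the weak subbundles and replaces $A$ by $A+\alpha$ \cite[Proposition 2.4]{FH10}, so it preserves smoothness of $E^u$ and $E^s$. Algebraic Anosov flows were classified by Tomter \cite{To70,To75}; see also \cite{BM}.

Let $\HH$ be a negatively curved symmetric space with maximal sectional curvature $-1$. Let $L$ be the universal covering group of $\Isom^0(\HH)$, and $\fl$ its Lie algebra. Let $\BB$ be the universal cover of the unit tangent bundle of $\HH$, with geodesic flow $g^t$. Fix $b_0\in\BB$ and let $Y\in\fl$ generate the transvections along its geodesic, so that
\[
g^t(lb_0)=l\exp(tY)b_0\qquad(l\in L).
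\]
The eigenvalues of $\ad Y$ are $0,\pm1$ if $\HH$ is real hyperbolic and $0,\pm1,\pm2$ otherwise. Put $\fl_0=\ker\ad Y$. The effective quotient $L^*$ of $L$ acts properly on $\BB$. It equals $L$ if $\dim\HH=2$ and $\Isom^0(\HH)$ otherwise.

\begin{definition}
A \emph{locally symmetric geodesic flow} is the flow $g^t$ on $\Gamma_0\backslash\BB$, where $\Gamma_0\subset L^*$ is a torsion-free uniform lattice. (If $\dim\HH=2$, these are the finite covers of geodesic flows of closed hyperbolic orbifolds.)
\end{definition}

\begin{definition}\label{Dtwist}
Let $\HH$ be real hyperbolic. A finite-dimensional real representation $\rho\colon L\to\GL(V)$, $V\neq0$, is \emph{spinorial} if all eigenvalues of $Y$ on $V$ lie in $\frac12+\Z$. Given such a $\rho$, let $\Gamma_0\subset L$ be a torsion-free uniform lattice and $\sigma\colon\Gamma_0\to\GL(V)$ a homomorphism whose image commutes with $\rho(L)$. We call $\sigma$ \emph{dominated} if there is a $\theta<\frac12$ such that for every compact $Q\subset\BB$ there is a $C$ with
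\begin{equation}\label{eqdom}
\|\sigma(\gamma)\|\le Ce^{\theta|t|}\quad\text{whenever}\quad g^tQ\cap\gamma Q\ne\varnothing.
\end{equation}
Suppose a group $\Gamma$ acts effectively on $\BB\times V$ by
\begin{equation}\label{eqaction}
\gamma(b,v)=\bigl(\bar\gamma b,\ \rho(\bar\gamma)\sigma(\bar\gamma)v+c_\gamma(b)\bigr),
\end{equation}
where the functions $c_\gamma$ are smooth and $g^t$-invariant, and $\gamma\mapsto\bar\gamma$ is a homomorphism onto $\Gamma_0$ whose kernel $\Lambda$ acts as a lattice of translations of $V$. Then $g^t\times\Id$ descends to the closed manifold $\Gamma\backslash(\BB\times V)$. We call this flow a \emph{twisted extension}. It is a \emph{twisted Tomter flow} if $\sigma$ is dominated and every $c_\gamma$ is constant.
\end{definition}

For trivial $\sigma$ a twisted Tomter flow is algebraic, of Tomter's mixed type. In general it is a fiberwise affine Anosov flow in the sense of \cite{BBGR}. The existence of nonalgebraic fiberwise Anosov flows, with no regularity requirement, is discussed in \cite{PZ}. Examples over a nonalgebraic 4-dimensional base are constructed in \cite{Zh}.

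\subsection{Rigidity}
The symplectic form enters the classification only through an invariant metric, and most of the argument needs only a connection.

\begin{theorem}\label{Tconn}
Let $\varphi$ be a transitive Anosov flow with smooth $E^u$ and $E^s$ that preserves a smooth linear connection. Then a finite cover of $\varphi$ is smoothly conjugate to a canonical time-change of a constant rescaling of one of the following: the suspension of a hyperbolic nilmanifold automorphism, a locally symmetric geodesic flow, or a twisted extension with dominated $\sigma$.

If $\varphi$ preserves a smooth pseudo-Riemannian metric, then in the last case the extension can be taken to be a twisted Tomter flow.
\end{theorem}

An invariant metric provides both a connection and an invariant volume, hence transitivity. So the second assertion extends Fang's classification of ``geometric'' Anosov flows \cite{Fa} from dimension 5 to all dimensions. We make no claim about flows that preserve no connection.

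\begin{corollary}\label{Cdim}
In Theorem~\ref{Tconn}, only suspensions occur if $\dim E^u\ne\dim E^s$, and only suspensions and geodesic flows occur if $\dim M\le6$.
\end{corollary}

Thus dimension 7 in Theorem~\ref{Texotic} is the least possible. We do not use the theorem of \cite{BFL}. We do use the following two earlier rigidity results.

\begin{theorem}[{\cite{BL}}]\label{TBL}
A transitive smooth Anosov diffeomorphism with smooth stable and unstable subbundles that preserves a smooth connection is smoothly conjugate to a hyperbolic affine automorphism of an infranilmanifold.
\end{theorem}

\begin{theorem}[{\cite[Theorem A.3]{Ha}, \cite[Theorems 3.1 and 3.4]{FH10}, \cite{FH10b}}]\label{Tforms}\leavevmode
\begin{enumerate}
\item If the differential of a smooth 1-form is invariant under the geodesic flow of a closed negatively curved locally symmetric manifold, then it is a constant multiple of the differential of the canonical 1-form.
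\item A smooth exact 2-form that is invariant under a hyperbolic nilmanifold automorphism vanishes.
\end{enumerate}
\end{theorem}

The proof has three parts. First, the space of lifted orbits is homogeneous under a group in which $\pi_1(M)$ is Zariski dense. This follows the strategy of \cite{BFL,BL}, which combines the open dense orbit theorem of Gromov \cite{Gr88} with completeness along stable and unstable leaves.

Second, a generic periodic element of $\pi_1(M)$ has a power that fixes a whole Weyl group orbit of points. Each of these points is a periodic orbit and hence hyperbolic, and this forces rank one. The use of loxodromic elements of Zariski dense subgroups in this subject comes from \cite{BL}.

The third part has no counterpart for contact flows. We show that the projection to the rank-one space has discrete holonomy and that its fibers close up to tori. Both facts come from the observation that a generic deck transformation that preserves a fiber has a fixed point in it.

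Spin representations already occur in Tomter's work. Condition \eqref{eqdom} is an Anosov condition on a representation in the spirit of Labourie \cite{La}. Twisting by a slowly growing commuting representation is also how nonstandard anti-de Sitter 3-manifolds are built \cite{Sa}.

Section~\ref{Smodels} treats the models. Section~\ref{Sresults} states the three parts as theorems and deduces the results above from them, and the remaining sections prove these theorems.

\section{Twisted Tomter flows}\label{Smodels}
For a finite-dimensional real $\fl$-module $V$ let $V_\mu$ be the $\mu$-eigenspace of $Y$, and put $V^\pm=\bigoplus_{\pm\mu>0}V_\mu$.

\begin{proposition}[Spinorial representations]\label{Pspin}
Let $\HH$ be any negatively curved symmetric space and $V\ne0$ an $\fl$-module with $V_0=0$.
\begin{enumerate}
\item $\HH$ is real hyperbolic, $V$ is spinorial, $\dim V^+=\dim V^-$, and each of $V_{1/2}$ and $V_{-1/2}$ generates $V$.
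\item If $\mathcal E\subset\End V$ is an $\fl$-submodule whose elements preserve $V^+$ and $V^-$, then $\mathcal E$ commutes with $\fl$.
\end{enumerate}
\end{proposition}

\begin{proof}
The restricted root with value 1 on $Y$ gives an $\mathfrak{sl}_2$-triple $(e,2Y,f)$. An irreducible $\mathfrak{sl}_2$-module without zero weight has only odd weights, and these are symmetric and include $\pm1$. So the eigenvalues of $Y$ lie in $\frac12+\Z$. If $\HH$ were not real hyperbolic, then $Y$ itself would be the neutral element of a triple and would have integer eigenvalues. This proves (1).

For (2), recall that $e\colon V_\mu\to V_{\mu+1}$ is surjective for $\mu\ge-\frac12$ and injective for $\mu\le-\frac12$. Suppose $Y$ acts nontrivially on $\mathcal E$, and let $T\ne0$ be an eigenvector for its largest eigenvalue $c$. Then $c$ is a positive integer and $Te=eT$. Since $T$ maps $V_\mu$ to $V_{\mu+c}$ and preserves $V^-$, it kills $V_\mu$ whenever $\mu<0<\mu+c$. In particular it kills $V_{-1/2}$, and hence $V^+=\sum_{j\ge1}e^jV_{-1/2}$.

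There remain the $\mu$ with $\mu+c<0$. Choose $j$ with $\mu+c+j=\frac12$. Then $e^jTV_\mu\subset TV_{1/2-c}=0$, and $e^j$ is injective on $V_{\mu+c}$. So $T=0$, a contradiction. Thus $Y$ acts trivially on $\mathcal E$, and so does the simple algebra $\fl$.
\end{proof}

For a twisted extension, the spaces $V^\pm(lb_0)=\rho(l)V^\pm$ define flow-invariant subbundles of the vertical tangent bundle of $\Gamma\backslash(\BB\times V)$, because $\sigma$ commutes with $\rho$.

\begin{proposition}[Domination]\label{Pdom}
A twisted extension contracts $V^+$ exponentially in positive time and $V^-$ exponentially in negative time if and only if $\sigma$ is dominated.
\end{proposition}

\begin{proof}
Choose a Euclidean norm on $V$ that is invariant under the stabilizer of $b_0$ and makes the $V_\mu$ orthogonal. Put $|v|_{lb_0}=|\rho(l)^{-1}v|$. Let $\|\cdot\|_b$ be a continuous family of norms that is invariant under $\Gamma_0$, acting through $\rho\sigma$. Let $Q$ be compact with $\Gamma_0Q=\BB$. Then $\|v\|_b\asymp|\sigma(\gamma)^{-1}v|_b$ for $b\in\gamma Q$, with constants that depend only on $Q$.

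If $b=lb_0\in Q$, $g^tb\in\gamma Q$ and $v=\rho(l)w$ with $w\in V_\mu$, it follows that
\[
\|v\|_b\asymp|w|,\qquad\|v\|_{g^tb}\asymp e^{-\mu t}|\sigma(\gamma)^{-1}w|.
\]
The condition $g^tQ\cap\gamma Q\neq\varnothing$ is unchanged by $(\gamma,t)\mapsto(\gamma^{-1},-t)$. Since $|\mu|\ge\frac12$, domination therefore implies the contractions.

Conversely, the contractions bound $\sigma(\gamma)^{-1}$ by $Ce^{\theta|t|}$ on $V_{1/2}$ if $t\ge0$ and on $V_{-1/2}$ if $t\le0$, with $\theta<\frac12$ independent of $Q$. By Proposition~\ref{Pspin}(1), restriction to either space is an injective linear map on the commutant of $\rho$. This gives \eqref{eqdom}.
\end{proof}

\begin{remark}\label{Rmodels}
If the $c_\gamma$ are constant, then $\Gamma$ preserves the splitting $T\BB\oplus V$. So a twisted Tomter flow is Anosov, with real-analytic subbundles $E^s_\BB\oplus V^+$ and $E^u_\BB\oplus V^-$. On $\BB\times V$ these do not depend on $\sigma$. If $\rho\sigma$ preserves a symplectic form $\omega_V$ on $V$, then $dA_\BB+\omega_V$ is a transverse symplectic form, where $A_\BB$ is the canonical form of $g^t$.
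\end{remark}

\begin{proposition}[Prescribed twisting]\label{Ptwist}
Let $\rho$ be a spinorial representation of $\SL(2,\R)$, and suppose a uniform lattice $\Gamma_1\subset\SL(2,\R)$ preserves a lattice $\Lambda\subset V$. Let $\Delta\subset\GL(\Lambda)$ be a finitely generated group that commutes with $\rho$. Then there are a torsion-free subgroup $\Gamma_2\subset\Gamma_1$ of finite index and an epimorphism $\sigma\colon\Gamma_2\to\Delta$ whose pullback to the preimage $\Gamma_0\subset L$ of $\Gamma_2$ is dominated. Hence $\Gamma_0\ltimes_{\rho\sigma}\Lambda$ defines a twisted Tomter flow.
\end{proposition}

\begin{proof}
Let $B$ be a wedge of $r\ge1$ circles of length 1 with an epimorphism $\pi_1(B)\to\Delta$. After passing to a subgroup of finite index, $\Gamma_1$ is the fundamental group of a closed hyperbolic surface $\Sigma$ of genus at least $r$. So there is a $\pi_1$-surjective Lipschitz map $\Sigma\to B$.

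For $j\ge2$ build a cover $B_j$ of $B$ as follows. Take a wedge of $r$ circles of length $j$, the $i$th of which wraps $j$ times around the $i$th circle of $B$. At each vertex other than the wedge point attach loops for the $r-1$ missing generators. Collapsing these loops and shrinking the long circles gives a $\pi_1$-surjective map $B_j\to B$ with Lipschitz constant $1/j$.

Let $\Sigma_j\to\Sigma$ be the cover induced by $B_j$. The composition $\Sigma_j\to B_j\to B$, whose second arrow is the map just built, is $\pi_1$-surjective with Lipschitz constant $O(1/j)$. It defines an epimorphism $\sigma$ from $\Gamma_2=\pi_1(\Sigma_j)$ to $\Delta$ with $\|\sigma(\gamma)\|\le Ce^{\theta d(z,\gamma z)}$, where $z\in\HH$ is a base point and $\theta=O(1/j)$. Since $d(z,\gamma z)\le|t|+O(1)$ when $g^tQ\cap\gamma Q\ne\varnothing$, it suffices to take $j$ large.
\end{proof}

\begin{example}\label{Equat}
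Let $\SL(2,\R)$ act on $V=M_2(\R)$ by left multiplication, and let
\[
\mathcal R=\left\{\begin{pmatrix}x&y\\3\bar y&\bar x\end{pmatrix}:x,y\in\Z[\sqrt2]\right\},
\]
where the bar is Galois conjugation. This is a lattice in $V$ and an order in a quaternion division algebra over $\mathbb Q$. So $\Gamma_1=\mathcal R\cap\SL(2,\R)$ is a uniform lattice. Applying Proposition~\ref{Ptwist} to $\mathcal R\otimes\Z^k$ shows that every finitely generated subgroup of $\GL(k,\Z)$ is the image of $\sigma$ for some twisted Tomter flow of dimension $4k+3$.

For a symplectic example put $\varepsilon=3+2\sqrt2$, and let $\Delta\cong\Z$ be generated by right multiplication by $\operatorname{diag}(\varepsilon,\varepsilon^{-1})\in\mathcal R$. Proposition~\ref{Ptwist} gives $\Gamma_2$ and an epimorphism $\chi\colon\Gamma_2\to\Z$. On the columns $v_1,v_2$ of $v\in V$ the monodromy is
\begin{equation}\label{eqexample}
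\gamma\cdot(v_1,v_2)=(\varepsilon^{\chi(\gamma)}\gamma v_1,\ \varepsilon^{-\chi(\gamma)}\gamma v_2).
\end{equation}
It preserves the symplectic form $\omega_V(v,w)=\det(v_1,w_2)+\det(v_2,w_1)$. The sum of $k$ copies of \eqref{eqexample} thus defines a transversely symplectic twisted Tomter flow of dimension $4k+3$.
\end{example}

\section{Rigidity results}\label{Sresults}
Unless stated otherwise, $\varphi$ now satisfies the hypotheses of Theorem~\ref{Tconn}, and $\Gamma=\pi_1(M)$ acts on the universal cover $\tM$. The \emph{metric case} is the one in which $\varphi$ preserves a pseudo-Riemannian metric. The hypotheses pass to finite covers.

\begin{theorem}\label{Thom}
The orbits of the lifted flow are the fibers of a principal $\R$-bundle $\tM\to\Oc$ over a manifold $\Oc$. After passing to a finite cover of $M$, the group $\Gamma$ embeds in a connected Lie group $G$ that acts effectively and transitively on $\Oc$, extending the action of $\Gamma$, and such that:
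\begin{enumerate}
\item $G$ preserves the splitting $T\Oc=E^u\oplus E^s$, the form $dA$, a connection and, in the metric case, the induced pseudo-Riemannian metric.
\item There is a covering homomorphism $p$ from $G$ onto the identity component $\bar G$ of a real linear algebraic group, and $p(\Gamma)$ is Zariski dense in $\bar G$.
\item There is a $p$-equivariant immersion $\iota$ of $\Oc$ into a Grassmannian on which $\bar G$ acts algebraically.
\end{enumerate}
\end{theorem}

\begin{remark}\label{Rhom}
Since $\Oc$ is simply connected, the stabilizer $H$ of a point $o$ is connected. By (1) it acts faithfully on $T_o\Oc=\fg/\fh$. The kernel of $p$ is central and therefore meets $H$ trivially. So $p$ maps $H$ isomorphically onto the identity component of the stabilizer of $\iota(o)$, which is the identity component of an algebraic group.

The unipotent radical $U$ of $\bar G$ is simply connected, and we identify it with its lift to a closed normal subgroup of $G$. The stabilizer of $\iota(o)$ in $U$ is algebraic, hence connected, hence equal to $U\cap H$. Thus \emph{$\iota$ embeds each $U$-orbit}. Finally, Zariski density passes to subgroups of finite index in $\Gamma$.
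\end{remark}

\begin{theorem}\label{Trank}
Either $U$ is transitive on $\Oc$, or there are a point $o\in\Oc$ and a Levi decomposition $\fg=(\fl\oplus\fc)\ltimes\fu$ with the following properties. The algebra $\fl$ belongs to a negatively curved symmetric space $\HH$, the isotropy algebra of $o$ is
\[
\fh=\fl_0\oplus\fc\oplus(\fh\cap\fu),
\]
and $Y$ has positive eigenvalues on $E^s_o$ and negative eigenvalues on $E^u_o$.
\end{theorem}

Write $\Oc_\BB$ for the space of orbits of $g^t$ in $\BB$.

\begin{theorem}\label{Tfiber}
Suppose $U$ is not transitive. After passing to a finite cover, a smooth time-change of $\varphi$ is smoothly conjugate to a locally symmetric geodesic flow \textup(in which case we put $V=0$\textup) or to a twisted extension with dominated $\sigma$. Under the resulting identification $\Oc=\Oc_\BB\times V$, the group $L\ltimes_\rho V$ acts by elements of $G$. In the metric case the $c_\gamma$ are constant.
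\end{theorem}

\begin{remark}\label{Rdensity}
We repeatedly use the following fact. If the flow acts on a smooth vector bundle $F\ne0$ over $M$ and expands it exponentially, then $F$ has a smooth positive fiberwise density $\nu$ with $\Lie_X\nu=\tau\nu$ and $\tau>0$. Indeed, take any density and form the geometric mean of its pullbacks by $\varphi^t$, $0\le t\le T$, with $T$ large.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{Tconn} from Theorems~\ref{Thom}, \ref{Trank} and \ref{Tfiber}]
Suppose first that $U$ is transitive. Since $U\cap H$ acts unipotently, $E^u\subset T\Oc$ has a $U$-invariant positive density $\nu_0$. It is unique up to scale, so each element of $G$ multiplies it by a constant. Let $\nu$ be a density on $E^u$ as in Remark~\ref{Rdensity}. Then $d\log(\nu/\nu_0)$ descends to a closed 1-form on $M$ that is positive on $X$. A nearby closed form with rational periods yields a connected global cross-section $\Sigma$.

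The return map to $\Sigma$ is a transitive Anosov diffeomorphism. Since $\Sigma$ is locally identified with $\Oc$, it has smooth subbundles and an invariant connection. By Theorem~\ref{TBL}, after a finite cover $X$ is a positive multiple of the generator $X_0$ of the suspension of a hyperbolic nilmanifold automorphism. The canonical form $A_0$ of $X_0$ is closed. The form $dA$ has $X$ in its kernel and restricts to an exact invariant form on the nilmanifold, so $dA=0$ by Theorem~\ref{Tforms}(2). Thus $\alpha=A-A_0$ is closed, and $X=X_0/A(X_0)=X_0/(1+\alpha(X_0))$.

Now suppose $U$ is not transitive. Let $X_0$ generate the time-change in Theorem~\ref{Tfiber}, and let $A_0$ be the canonical form of the geodesic flow, or its pullback to $M$. Average $A$ over the torus $V/\Lambda$ acting on $\Lambda\backslash\tM$. The result $\bar A$ is invariant under $\Gamma$ and $V$, and $\bar A(X_0)>0$. Also $d\bar A=dA$, because $dA$ is $V$-invariant.

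We claim that $\bar A$ descends to $\Gamma_0\backslash\BB$. By $V$-invariance, $d\bar A$ vanishes on pairs of vertical vectors. At the base point of $\Oc_\BB\times V$ the eigenvalues of $Y$ are integers on the first factor and lie in $\frac12+\Z$ on the second. So the invariant form $dA$ pairs the two factors trivially there, and everywhere by $L\ltimes V$-invariance. Hence $d(\bar A(v))=-d\bar A(v,\cdot)=0$ for $v\in V$. The restriction of $\bar A$ to the vertical bundle is therefore flow-invariant. It vanishes on $V^+$ and $V^-$ by Proposition~\ref{Pdom}, and the claim follows.

We obtain $d\bar A=\kappa\,dA_0$ for a constant $\kappa$. If $n=\dim\HH\ge3$, this is Theorem~\ref{Tforms}(1). If $n=2$, both forms are $L$-invariant 2-forms on the surface $\Oc_\BB$. On $\Gamma_0\backslash\BB$, Stokes' theorem gives
\[
\int(\bar A(X_0)-\kappa)\,A_0\wedge dA_0^{\,n-1}=\int(\bar A-\kappa A_0)\wedge dA_0^{\,n-1}=0,
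\]
so $\kappa>0$. With $X_1=X_0/\kappa$ and the closed form $\alpha=A-\kappa A_0$ we have $X=X_0/A(X_0)=X_1/(1+\alpha(X_1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain} from Theorem~\ref{Tconn}]
The models have smooth subbundles (see Remark~\ref{Rmodels}). This gives (2)$\Rightarrow$(1) and the ``if'' part of the last assertion.

Assume (1). The form $\omega$ is invariant, so $E^u$ and $E^s$ are isotropic. Let $J$ be $+1$ on $E^u$, $-1$ on $E^s$ and $0$ on $X$. Then $A\otimes A+\omega(\cdot,J\cdot)$ is a smooth invariant pseudo-Riemannian metric, and Theorem~\ref{Tconn} gives (2).

Finally, assume only that the weak subbundles are smooth. They induce a smooth splitting of each local transversal, which therefore carries a holonomy-invariant metric $\omega(\cdot,J\cdot)$. Project its Levi-Civita connection to the unstable summand and pull back along the flow lines. This defines a connection $\nabla$ on $F=(\R X\oplus E^u)/\R X$ such that $\nabla_X=\Lie_X$ and the curvature has $X$ in its kernel.

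Take $\nu$ on $F$ as in Remark~\ref{Rdensity} and write $\nabla\nu=\beta\otimes\nu$. Then $\beta(X)=\tau>0$ and $d\beta(X,\cdot)=0$. So the flow of $X/\tau$ preserves $\beta$, which is thus its canonical form. Its strong subbundles are the intersections of the weak ones with $\ker\beta$. They are smooth, and (1)$\Rightarrow$(2) applies to this time-change.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cdim}]
The first claim follows from $\dim V^+=\dim V^-$. A twisted extension of dimension at most 6 would have $\dim\HH=\dim V=2$. Then $\rho$ is the standard representation and $\sigma$ is scalar, and $\sigma=\pm1$ because a lattice is preserved. So the cocompact subgroup $\rho(\Gamma_0)$ of $\SL(2,\R)$ preserves a lattice in $\R^2$. This is impossible, since $\SL(2,\Z)$ is not cocompact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Texotic} from Theorem~\ref{Tconn}]
Take the flow defined by $k$ copies of \eqref{eqexample}, with fiber $V/\Lambda$ and fundamental group $\Gamma=\Gamma_0\ltimes\Lambda$. Only the claim about $\Gamma$ remains to be proved.

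Let $\psi$ be an algebraic Anosov flow on $\Delta\backslash G/K$, generated by $Z\in\fg$. Then $\fg=\mathfrak k\oplus\mathfrak m$, where $\mathfrak m$ is the sum of $\R Z$ and the generalized eigenspaces of $\ad Z$ off the imaginary axis \cite[Proposition 1]{BM}. The flow has smooth subbundles, and it preserves the Haar volume and the canonical connection of this reductive decomposition. So Theorem~\ref{Tconn} applies to $\psi$. Moreover,
\begin{itemize}
\item[($*$)] the ratios $\log|\zeta|/\log|\zeta'|$, where $\zeta,\zeta'$ are eigenvalues of the return map of one periodic orbit, range over a finite set as the orbit varies.
\end{itemize}
Indeed, they are ratios of real parts of eigenvalues of $\ad Z$. Property ($*$) survives finite covers and time-changes.

Suppose a subgroup $\Gamma'\subset\Gamma$ of finite index is the fundamental group of a finite cover of $\psi$. After shrinking $\Gamma'$, this cover is a time-change of a model in Theorem~\ref{Tconn}. Since $\Gamma'$ is not solvable, the model fibers over the geodesic flow of a quotient of some $\HH'$. Its fiber is a torus $V'/\Lambda'$, possibly a point.

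A lattice in a simple Lie group with trivial center has no nontrivial solvable normal subgroup. So the actions of $\Gamma'$ on $\HH$ and on $\HH'$ have the same kernel $\Theta$, namely the largest solvable normal subgroup. The first description shows that $\Theta$ contains $\Lambda\cap\Gamma'$, that it acts trivially on $V$, and that $\Gamma'/\Theta$ has finite index in $\Gamma_2$. The second shows that $[\Gamma',\Theta]\subset\Lambda'$. Some element of $\Gamma'$ acts hyperbolically on $V$, so $\Lambda\cap\Lambda'$ has finite index in $\Lambda$. Thus $V$ is a $\Gamma'$-submodule of $V'$.

Let $1\ne\gamma\in\Gamma'/\Theta$. It has infinite order, so it has an axis in $\HH'$. The return map of the torus over the corresponding closed orbit is affine and hyperbolic, so it has a periodic point. Hence the eigenvalues on $V$ of some nonzero power of $\gamma$ are eigenvalues of a return map of $\psi$. If $t(\gamma)$ is the translation length of $\gamma$ in $\HH$, then ($*$) and \eqref{eqexample} show that
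\[
\frac{t(\gamma)/2+\chi(\gamma)\log\varepsilon}{t(\gamma)/2-\chi(\gamma)\log\varepsilon}
\]
takes only finitely many values. So does $\chi(\gamma)/t(\gamma)$.

Now choose $\gamma_1\ne1$ and $\gamma_2$ in $\Gamma'/\Theta$ with $\chi(\gamma_1)=0\ne\chi(\gamma_2)$. In an eigenbasis of $\gamma_1$ the diagonal entries of $\gamma_2$ are not both zero, because $\gamma_2$ is hyperbolic. So $\tr(\gamma_1^j\gamma_2)$ and $t(\gamma_1^j\gamma_2)$ are unbounded for $j\in\Z$, while $\chi(\gamma_1^j\gamma_2)$ is a nonzero constant. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{Thom}}
\subsection{Local homogeneity}
Project the given connection to $E^u$ and to $E^s$, and declare $X$ parallel. This gives an invariant connection $\nabla$ for which $X$, $E^u$ and $E^s$ are parallel. Let $P\to M$ be the bundle of frames made of $X$, a basis of $E^u$ and a basis of $E^s$.

In the metric case, invariance forces $E^u$ and $E^s$ to be isotropic and orthogonal to $X$. So the metric pairs them nondegenerately. We then start from the Levi-Civita connection, so that $\nabla$ preserves this pairing, and we admit only frames in which the two bases are dual.

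In either case $\nabla$ is a connection on $P$, and the structure group $K$ is real algebraic. A \emph{local automorphism} is a local diffeomorphism that preserves $P$ and $\nabla$. On a connected domain it is determined by its 1-jet at one point.

Let $\{e_i\}$ be the frame field on $P$ that consists of the standard horizontal fields of the coordinate vectors and a basis of fundamental vertical fields. \emph{Each $e_i$ is complete.} This is clear for the vertical fields and for the lift of $X$. A geodesic tangent to $E^u$ stays in an unstable leaf. It is defined for all time because $\exp v=\varphi^t(\exp D\varphi^{-t}v)$ and $D\varphi^{-t}v\to0$ as $t\to\infty$. The same argument applies to $E^s$.

Let $F_r\colon P\to W_r$ record the components of the torsion, the curvature and their covariant derivatives up to order $r$. This is a $K$-equivariant map to a vector space, and it is invariant under the derivative of the flow. The image of the fiber over a point with dense orbit is a $K$-orbit $Z_r$, and $F_r(P)\subset\overline{Z_r}$. Orbits of real algebraic groups are locally closed submanifolds. So $F_r^{-1}(Z_r)$ is open, and $F_r$ maps it submersively onto $Z_r$.

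The numbers $\dim Z_r$ are nondecreasing and bounded by $\dim K$. Choose $r$ such that the projection $Z_{r+1}\to Z_r$ is a local diffeomorphism. Put $F=F_{r+1}$, $Z=Z_{r+1}$ and $P'=F^{-1}(Z)$. Then $P'$ is the part of $P$ over a nonempty open invariant set $\Omega$. The derivatives $e_iF_r$ are linear functions of $F$. Consequently, on $P'$ each $e_i$ is $F$-related to a smooth vector field $\bar e_i$ on $Z$.

The set $\Omega$ contains a periodic point $z$ and therefore its stable and unstable leaves. So the integral curve of any $e_i$ through a frame over $z$ stays in $P'$ for all time. The frames over $z$ are mapped onto $Z$, so $\bar e_i$ is complete. It follows that no integral curve of $e_i$ leaves $P'$: at a first exit time, $F$ would by continuity still take a value in $Z$. Since the $e_i$ span $TP$, the invariant set $P\smallsetminus P'$ is open as well. Thus $\Omega=M$.

From now on $P$ and $F$ are lifted to $\tM$. The fields $(e_i,e_i)$ are tangent to the submanifold
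\[
\mathcal S=\{(q,q')\in P\times P:F(q)=F(q')\}.
\]
They span an involutive distribution on $\mathcal S$, because the coefficients of $[e_i,e_j]$ are functions of $F_0$. Its plaques are graphs of local diffeomorphisms of $P$ that preserve every $e_i$, and these are the lifts of local automorphisms. So $q$ can be mapped to $q'$ by a local automorphism if and only if $F(q)=F(q')$.

\subsection{Global homogeneity}
Let $e_1,\dots,e_d$ be the horizontal fields, and let $\Phi_s$, for $s\in\R^d$, be the composition of their flows for the times $s_1,\dots,s_d$. Projecting $s\mapsto\Phi_s(q)$ to $\tM$ gives a chart around the foot point $x$ of $q$. By compactness of $M$, we can choose $q$ over each $x$ so that this chart covers a ball whose radius is independent of $x$.

Suppose a germ of automorphism at $x$ sends $q$ to $q'$. Since the $e_i$ are complete, $s\mapsto(\Phi_sq,\Phi_sq')$ is defined for all $s$. It takes values in one leaf of $\mathcal S$. So the map that sends the foot point of $\Phi_sq$ to that of $\Phi_sq'$ agrees near each point of the ball with a local automorphism, and it extends the germ.

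Thus germs of automorphisms can be continued along all paths. As $\tM$ is simply connected, each germ extends to $\tM$. The extension is invertible because the inverse germ extends too.

Hence the automorphism group $G_1$ of $\tM$ is transitive. It is a Lie group, being a closed group of affine transformations. It contains $\Gamma$, and it contains the flow in its center. The isotropy group $H_{1,x}$ is isomorphic, by its linear action on $T_x\tM$, to the stabilizer of $F(q)$ in $K$. So it is real algebraic, and $G_1$ has finitely many components. An element of $\fg_1$ is a vector field determined by its value and its covariant derivative at $x$. Therefore the adjoint action of $H_{1,x}$ on $\fg_1$ is algebraic.

\subsection{Zariski density}
Let $x$ lie over a periodic point. The return map defines an element of $H_{1,x}$. Its hyperbolic Jordan component is $\exp a$ with $a\in\fh_{1,x}$. The operator $\ad a$ is diagonalizable over $\R$, and its kernel on $\fg_1/\fh_{1,x}=T_x\tM$ is $\R X$. This has three consequences.
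\begin{itemize}
\item The normalizer of $\fh_{1,x}$ in $\fg_1$ is $\fh_{1,x}+\R X$. By homogeneity this holds for all $x$.
\item The center of $\fg_1$ is $\R X$, because a central element of $\fh_{1,x}$ vanishes everywhere.
\item $\ad\fg_1$ is spanned by the algebraic Lie algebra $\ad\fh_{1,x}$ and by nilpotent elements, which come from the eigenvectors of $\ad a$ with nonzero eigenvalue. So it is algebraic \cite[7.7]{Bo}.
\end{itemize}
Define $\iota(x)=\fh_{1,x}$, a point of a Grassmannian of $\fg_1$. This map is equivariant, and $\ker D\iota=\R X$.

Let $\mathbf G$ be the real Zariski closure of $\Ad\Gamma$ in $\GL(\fg_1)$. Its Lie algebra lies in $\ad\fg_1$. The group $G_2=\{g\in G_1:\Ad g\in\mathbf G\}$ contains $\Gamma$ and the flow, and $\Ad(G_2^0)=\mathbf G^0$.

Let $x_0$ lie over a point with dense orbit. The orbit $\mathbf G\iota(x_0)$ is semialgebraic, and its closure contains $\iota(\tM)$. So it has dimension at least $\dim M-1$, and $G_2x_0$ is open. Being invariant under $\Gamma$ and the flow, $G_2x_0$ contains a lift of a periodic point together with its stable and unstable leaves. By homogeneity it is saturated by stable leaves, unstable leaves and flow lines. Its complement is then open by local product structure, so $G_2x_0=\tM$.

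The isotropy groups of $G_2$ are algebraic, so $G_2$ has finitely many components. Replace $\Gamma$ by $\Gamma\cap G_2^0$. Then $\Ad\Gamma$ is Zariski dense in $\bar G=\mathbf G^0$.

The stabilizer of $x$ in $G_2^0$ is connected because $\tM$ is simply connected. Its product $J$ with $\varphi^\R$ is the identity component of the stabilizer of $\iota(x)$, hence closed. So $\Oc=G_2^0/J$ is a manifold, and the fibers of $\tM\to\Oc$ are the flow lines. They are not circles, since otherwise homogeneity would give $\varphi^T=\Id$ for some $T\ne0$. Likewise $\Gamma\cap\varphi^\R$ is trivial.

The subgroup $\varphi^\R$ is the identity component of $\ker\Ad$. Put $G=G_2^0/\varphi^\R$, and let $p$ be induced by $\Ad$. The action of $G$ on $\Oc$ is effective because automorphisms are determined by 1-jets. Vector fields on $\Oc$ correspond to flow-invariant sections of $E^u\oplus E^s$, so $\nabla$, $dA$ and the metric descend to $\Oc$. So does $\iota$. This proves Theorem~\ref{Thom}.\qed

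\section{Proof of Theorem~\ref{Trank}}
\subsection{Fixed points}
If $1\ne\gamma\in\Gamma$ fixes $o\in\Oc$, then $\gamma x=\varphi^Tx$ for the points $x$ over $o$, with $T\ne0$. The derivative of $\gamma$ at $o$ is the inverse of the linearized time-$T$ return map. Periods are bounded below and hyperbolicity is uniform, so we have the following.

\begin{lemma}\label{Lhyp}
There is a $\delta_0>0$ with the following property. If $1\ne\gamma\in\Gamma$ fixes $o$, then for either $\gamma$ or $\gamma^{-1}$ all eigenvalues on $E^s_o$ have modulus at least $e^{\delta_0}$ and all eigenvalues on $E^u_o$ have modulus at most $e^{-\delta_0}$.\qed
\end{lemma}

If this holds for $\gamma$ itself, we say that $\gamma$ is \emph{forward} at $o$.

An element $g\in G$ is \emph{regular} if the algebraic multiplicity of the eigenvalue 1 of $\Ad g$ on $\fg$ takes its least possible value $r$. This is the nonvanishing of a polynomial function $R$ on $\bar G$ at $p(g)$. It depends only on $gU$, because $U$ acts trivially on the composition factors of $\fg$.

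\begin{lemma}\label{Lfix}
A regular element of $G$ that preserves a $U$-orbit in $\Oc$ has a fixed point in that orbit.
\end{lemma}

\begin{proof}
We first show that a regular element of a stabilizer $H$ has no eigenvalue 1 on $\fg/\fh$. By Lemma~\ref{Lhyp} and homogeneity, some element of $H$ has no such eigenvalue. By analyticity, these elements are dense in the connected group $H$. For each of them the eigenvalue 1 has multiplicity at least $r$ on $\fh$. This is a closed condition, so it holds on all of $H$. For a regular element no multiplicity is left for $\fg/\fh$.

Let $U=U^1\supset U^2\supset\cdots$ be the lower central series. Suppose the regular element $g$ preserves an orbit $U^io$. Write $g=uh$ with $u\in U^i$ and $ho=o$. Then $h$ is regular. The set of $U^{i+1}$-orbits in $U^io$ is the vector space $\fu^i/(\fu^{i+1}+\fu^i\cap\fh)$. On it $g$ acts affinely, and the linear part is a subquotient of the action of $h$ on $\fg/\fh$. It has no eigenvalue 1, so $g$ preserves a $U^{i+1}$-orbit. Induction on $i$ finishes the proof.
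\end{proof}

Call $g\in G$ \emph{loxodromic} if the hyperbolic component of its image in $\bar G/U$ is conjugate into the interior of a Weyl chamber. If $\bar G/U$ has no restricted roots, this condition is empty. We call a subset of $G$ Zariski dense if its image in $\bar G$ is.

\begin{lemma}\label{Lperiodic}
The loxodromic elements of $\Gamma$ that have a fixed point in $\Oc$ are Zariski dense.
\end{lemma}

\begin{proof}
An \emph{$\epsilon$-chain} is a path in $M$ made of one or more pieces, each of which is an orbit segment of duration at least 1 followed by a geodesic of length less than $\epsilon$ for a fixed Riemannian metric. The classes of closed $\epsilon$-chains based at a point $x_0$ form a semigroup $S\subset\Gamma$. For small $\epsilon$, shadowing shows that every closed chain is freely homotopic to a periodic orbit, possibly traversed several times. So every element of $S$ has a fixed point in $\Oc$.

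Next, $S$ generates $\Gamma$; compare \cite{Fr}. Consider the connected cover of $M$ that belongs to the subgroup generated by $S$. Let $D$ be the set of endpoints of lifts of chains that start at its base point. The set $D$ is open, and it projects onto $M$ by transitivity. It projects injectively: continuing two of its points over $y$ along one chain from $y$ to $x_0$ brings both to the base point. So the cover has a section and is trivial.

The Zariski closure of a semigroup is a group, so $S$ is Zariski dense. A Zariski dense subsemigroup of a connected semisimple real algebraic group contains a loxodromic element (\cite{BL}; see \cite[Chapter 6]{BQ}). So $S$ contains a loxodromic element $\gamma_0$.

Suppose $\gamma\in S$ maps the attracting flag of $\gamma_0$ to a flag transverse to the repelling one. This is a nonempty Zariski open condition. Then $\gamma_0^j\gamma$ is loxodromic for all $j\geq j_0$, for some $j_0$. The Zariski closure of $\{p(\gamma_0)^j:j\ge j_0\}$ is a group, so $p(\gamma)$ lies in the Zariski closure of the $p(\gamma_0^j\gamma)$, $j\ge j_0$. The lemma follows.
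\end{proof}

\subsection{The Weyl group}
By Lemma~\ref{Lperiodic} there is a regular loxodromic element $\gamma\neq1$ of $\Gamma$ with a fixed point $o$. Replacing it by its inverse if necessary, we assume that it is forward at $o$. Let $\exp a$ be the hyperbolic component of $p(\gamma)$. By Lemma~\ref{Lhyp},
\begin{equation}\label{eqker}
\ker\ad a\subset\fh.
\end{equation}

Being regular, $p(\gamma)$ lies in a unique Cartan subgroup. This is the centralizer of a maximal torus, defined over $\R$, that contains the semisimple part of $p(\gamma)$ \cite[\S12]{Bo}. Let $\ft\ni a$ be the Lie algebra of this torus. Choose a Levi decomposition $\fg=\fr\ltimes\fu$ with $\fr$ reductive and $\ft\subset\fr$ \cite{Mo}.

Let $\fa\ni a$ be the Lie algebra of a maximal split torus of the Levi factor, and $W$ the restricted Weyl group. No root of $(\fr,\fa)$ vanishes on $a$. So $\ft$ centralizes $\fa$, and $\fa\subset\ft$ by maximality. Thus $p(\gamma)$ centralizes $\fa$.

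Let $Z\subset G$ be the connected subgroup whose Lie algebra is the centralizer of $\fa$ in $\fg$. By \eqref{eqker}, $Z\subset H$. The centralizer of $\fa$ in $\bar G$ has finitely many components, and $p$ is injective on $H$. So $\gamma^j\in Z$ for some $j\ge1$.

Every element of $W$ has a representative $w\in G$ that normalizes $\fa$, and hence $Z$. Therefore $w\gamma^jw^{-1}\in H$, that is, \emph{$\gamma^j$ fixes $w^{-1}o$}. Its eigenvalues there on $E^s$ and $E^u$ have the moduli $e^{j\mu(wa)}$, where $\mu$ runs through the weights of $\fa$ on $E^s_o$ and $E^u_o$, respectively. Lemma~\ref{Lhyp} gives:
\begin{itemize}
\item[($**$)] For each $w\in W$, either $\mu(wa)$ has the same sign as $\mu(a)$ for all weights $\mu$ of $\fg/\fh$, or it has the opposite sign for all of them.
\end{itemize}

If $\fh+\fu=\fg$, then all $U$-orbits are open and $U$ is transitive. Otherwise let $\beta$ be a weight of $\fg/(\fh+\fu)$. It is a root of $\fr$ by \eqref{eqker}. The orbit $Wa$ meets every chamber, in particular two adjacent chambers separated by the wall $\ker\beta$. Between these $\beta$ changes sign. By ($**$) all weights of $\fg/\fh$ then change sign, but the only roots that do so are the multiples of $\beta$. Hence every root space $\fr_{\beta'}$ with $\beta'\notin\R\beta$ lies in the subalgebra $\fh+\fu$.

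Let $\fl$ be the simple ideal of $\fr$ that contains $\fr_\beta$. Consider the subalgebra generated by the root spaces of $\fl$ for the roots outside $\R\beta$. It is normalized by the zero weight space and by the root spaces for multiples of $\beta$, so it is an ideal of $\fl$. It lies in $\fh+\fu$, whereas $\fl$ does not. So it is zero, and $\fl$ has real rank one.

Write $\fr=\fl\oplus\fc$ and $a=tY+c$ with $t>0$ and $c\in\fc$, where $Y\in\fa\cap\fl$ is normalized as in Section~\ref{Sbackground}. The reflection in $\beta$ sends $a$ to $-tY+c$ and changes the sign of $\beta$. For each weight $\mu$ of $E^s_o$, ($**$) therefore gives
\[
\mu(tY+c)>0>\mu(-tY+c),
\]
so $\mu(Y)>0$. In the same way $Y$ has negative eigenvalues on $E^u_o$. In particular, $\fh$ contains the centralizer of $Y$ in $\fg$, and hence $\fl_0\oplus\fc$.

It remains to show that the image of $\fh$ in $\fl=\fg/(\fc+\fu)$ is no larger than $\fl_0$. Let $\fp\subset\fg$ be the preimage of $E^s_o$. It consists of the fields tangent to the stable leaf of $o$, so it is a subalgebra. Its image in $\fl$ contains the sum $\fl_{\ge0}$ of the nonnegative eigenspaces of $\ad Y$. This is a maximal subalgebra because $\fl$ has rank one.

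Suppose the image were all of $\fl$. Since $\fc\subset\fp$, we would have $\fp+\fu=\fg$, and so $Y\in[\fp,\fp]+\fp\cap\fu$. Both summands act with trace zero on $\fg/\fp\cong E^u_o$, but $Y$ has negative trace there. So the image is $\fl_{\ge0}$. Symmetrically, the preimage of $E^u_o$ has image $\fl_{\le0}$. Since $\fh$ lies in both preimages, its image is $\fl_0$.\qed

\section{Proof of Theorem~\ref{Tfiber}}
\subsection{The projection to the geodesic flow}
The universal cover of $G$ is $(L\times C)\ltimes U$, where $C$ is simply connected with Lie algebra $\fc$. By Theorem~\ref{Trank} the stabilizer of $o$ in it, being connected, is $(L_0\times C)\ltimes(H\cap U)$. Here $L_0$ is the connected subgroup with Lie algebra $\fl_0$, and $L/L_0=\Oc_\BB$. So there is a fibration
\[
\pr\colon\Oc\to\Oc_\BB
\]
whose fibers are the $U$-orbits. It maps $E^u$ and $E^s$ onto the corresponding subbundles for the geodesic flow, because on both sides these are given by the signs of the eigenvalues of $Y$.

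Assign to $b\in\BB$ its orbit together with the Riemannian density on $E^u_b$. The geodesic flow multiplies this density by $e^{ht}$ for a constant $h>0$. So $\BB$ is identified, $L$-equivariantly, with the bundle of positive densities on $E^u\subset T\Oc_\BB$. In particular, $L^*$ acts effectively on $\Oc_\BB$. Thus $\pr$ is equivariant with respect to a homomorphism $\pi\colon G\to L^*$.

Choose a density $\nu$ on $E^u/(E^u\cap\ker D\pr)$ over $M$ as in Remark~\ref{Rdensity}. It assigns to each point of $\tM$ a density on the unstable space at its image in $\Oc_\BB$, that is, a point of $\BB$. This map $\tM\to\BB$ is $\pi$-equivariant for $\Gamma$, and it sends the flow of $X_0=hX/\tau$ to $g^t$. We obtain a $\Gamma$-equivariant isomorphism of principal $\R$-bundles over $\Oc$,
\begin{equation}\label{eqproduct}
\tM\cong\Oc\times_{\Oc_\BB}\BB,
\end{equation}
where $\R$ acts by the flow of $X_0$ on the left and by $g^t$ on the right.

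\begin{lemma}\label{Ldiscrete}
$\Gamma_0=\pi(\Gamma)$ is a uniform lattice in $L^*$.
\end{lemma}

\begin{proof}
It acts cocompactly on $\BB$ because $M$ is compact. The Lie algebra of its closure is an ideal of $\fl$, by Zariski density. So $\Gamma_0$ is either discrete or dense. Suppose it is dense.

For a neighborhood $\mathcal V$ of the identity in $L^*$, let $Z_{\mathcal V}$ be the Zariski closure of $p(\Gamma\cap\pi^{-1}\mathcal V)$. By the descending chain condition, $Z_{\mathcal V}$ is the same set for all small $\mathcal V$. This set is closed under multiplication, so it is a group. Since $\Gamma_0$ is dense in the connected group $L^*$, the set $\Gamma\cap\pi^{-1}\mathcal V$ generates $\Gamma$. So it is Zariski dense. By translation, $\Gamma\cap\pi^{-1}\mathcal W$ is Zariski dense for every nonempty open $\mathcal W\subset L^*$. In particular it contains a regular element.

Let $\mathcal W$ consist of the elements that have a fixed point in $\Oc_\BB$ at which all eigenvalues $\zeta$ satisfy $0<\bigl|\log|\zeta|\bigr|<\delta_0$. This set is open, and it contains $\exp tY$ for small $t>0$. A regular $\gamma\in\Gamma\cap\pi^{-1}\mathcal W$ preserves the $U$-orbit over such a fixed point. By Lemma~\ref{Lfix} it fixes a point of that orbit, and the numbers $\zeta$ are among its eigenvalues there. This contradicts Lemma~\ref{Lhyp}.
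\end{proof}

After passing to a finite cover, $\Gamma_0$ is torsion-free and acts freely on $\BB$. Put $\Lambda=\Gamma\cap\ker\pi$. By \eqref{eqproduct}, the fibers of $M\to\Gamma_0\backslash\BB$ are the quotients of $U$-orbits by $\Lambda$. So \emph{$\Lambda$ acts freely, properly and cocompactly on every $U$-orbit}. In particular it is finitely generated. Since $\iota$ embeds these orbits, $p$ is injective on $\Lambda$ and $p(\Lambda)$ is discrete.

\subsection{The fibers}
\begin{lemma}\label{Lmodulus}
For $\lambda\in\Lambda$, all eigenvalues of $p(\lambda)$ have modulus 1.
\end{lemma}

\begin{proof}
Let $m=\dim\Oc$. Regularity of $g,g^2,\dots,g^m$ is a nonempty Zariski open condition on $p(g)$. So Lemma~\ref{Lperiodic} gives a $\gamma\in\Gamma$ that satisfies it and is forward at a fixed point $o'$. Let $H'$ be the stabilizer of $o'$. The stabilizer of the orbit $Uo'$ is $H'U$, and it contains $\gamma$ and $\Lambda$.

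Let $\ell$ be the semisimplification of the representation of $H'$ on $E^u_{o'}\oplus(E^s_{o'})^*$. It is trivial on the unipotent normal subgroup $H'\cap U$. So it extends to a representation of $H'U$ that is trivial on $U$. If $g\in H'U$ fixes $uo'$ with $u\in U$, then $\ell(g)=\ell(u^{-1}gu)$. So $\ell(g)$ has the eigenvalues of $g$ on $E^u\oplus(E^s)^*$ at $uo'$.

Suppose $\gamma^j\lambda^k$ is regular, where $j\ge1$ and $k\in\Z$. By Lemma~\ref{Lfix} it has a fixed point in $Uo'$. It acts on $\Oc_\BB$ as $\gamma^j$ does, so it contracts a nonzero quotient of $E^u$ there. By Lemma~\ref{Lhyp} it is forward. Hence
\[
|\tr\ell(\gamma^j\lambda^k)|\le m.
\]
By the Cayley--Hamilton theorem, $\Id$ is a linear combination of $\ell(\gamma),\dots,\ell(\gamma)^m$. So $\tr\ell(\lambda)^k$ is bounded on the set of those $k\in\Z$ for which
\[
f(k)=\prod_{j=1}^mR\bigl(p(\gamma)^jp(\lambda)^k\bigr)\ne0.
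\]

The function $f$ is an exponential polynomial. By the Skolem--Mahler--Lech theorem \cite{Le} there is an $s\ge1$ such that, on each residue class modulo $s$, $f$ vanishes either identically or only finitely often. Since $f(0)\ne0$, the sequence $\tr\ell(\lambda)^{sk}$, $k\in\Z$, is bounded. So all eigenvalues of $\ell(\lambda)$ have modulus 1.

Write $\lambda=h'u$ with $h'\in H'$ and $u\in U$. The hyperbolic component of $p(h')$ lies in $p(H')$, and we have just shown that it acts trivially on $T_{o'}\Oc$. By Remark~\ref{Rhom} it is trivial. Finally, $p(\lambda)$ and $p(h')$ have the same eigenvalues, because they differ by an element of the unipotent radical.
\end{proof}

\begin{lemma}\label{Lnil}
After passing to a finite cover, $\Lambda$ is a uniform lattice in a connected subgroup $N\subset U$ that is normal in $G$ and simply transitive on every $U$-orbit.
\end{lemma}

\begin{proof}
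An irreducible linear group with bounded traces is bounded, since the trace form is nondegenerate on the algebra that it spans. By Lemma~\ref{Lmodulus}, $p(\Lambda)$ is therefore conjugate to a group of block triangular matrices with orthogonal diagonal blocks. The Lie group of all such matrices has polynomial growth. So its finitely generated discrete subgroup $p(\Lambda)$ has polynomial growth and is virtually nilpotent \cite{Gr81}.

Let $\mathbf N$ be the Zariski identity component of the Zariski closure of $p(\Lambda)$. It is nilpotent, and it is normalized by $p(\Gamma)$ and hence by $\bar G$. Its unique maximal torus is then normalized by the connected group $\bar G$, and is therefore central. But the center of $\fg$ is trivial: it commutes with $Y$, so it lies in $\fh$, and the action is effective. Thus $\mathbf N$ is unipotent. Its real points form a connected subgroup $N\subset U$ that is normal in $G$.

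By Selberg's lemma we can pass to a subgroup of finite index in $\Gamma$ whose image in the linear group $\bar G/N$ is torsion-free. This does not change $N$, and now $p(\Lambda)\subset N$. An element $\lambda\in\Lambda$ and the element $p(\lambda)\in N\subset G$ both preserve every $U$-orbit, and their actions agree after composition with $\iota$. So they are equal, and $\Lambda\subset N$.

A discrete Zariski dense subgroup of a unipotent group is a uniform lattice \cite[Chapter II]{Ra}. Since $\Lambda$ acts properly on each $U$-orbit, so does $N$. The action is free because $N$ has no nontrivial compact subgroup. Both $N$ and the $U$-orbit are contractible manifolds on which $\Lambda$ acts freely, properly and cocompactly, so they have the same dimension. Hence the $N$-orbits are open in the $U$-orbit, and there is only one.
\end{proof}

\subsection{The model}
If $N$ is trivial, then \eqref{eqproduct} says that $X_0$ generates a locally symmetric geodesic flow, and we are done.

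Suppose $N$ is nontrivial. Its Lie algebra $\fn$ is an $\fl$-module with $\fn\cap\fh=0$, so $Y$ is invertible on it. By Proposition~\ref{Pspin}(1), $\HH$ is real hyperbolic and $\fn$ is spinorial. The eigenvalues of $Y$ on $[\fn,\fn]$ are integers, being sums of two elements of $\frac12+\Z$. So $[\fn,\fn]=0$. Thus $N$ is a vector space $V$ with a spinorial representation $\rho$ of $L$, and $\Lambda$ is a lattice in it.

The map $(lL_0,v)\mapsto v\cdot lo$ identifies $\Oc_\BB\times V$ with $\Oc$, equivariantly for $L\ltimes_\rho V$. Since $V$ is normal in $G$, each $g\in G$ acts by
\begin{equation}\label{eqG}
g(y,v)=\bigl(\pi(g)y,\ \Ad(g)v+c_g(y)\bigr)
\end{equation}
with a smooth function $c_g$ on $\Oc_\BB$. By \eqref{eqproduct}, $\tM=\BB\times V$, and the flow of $X_0$ is $g^t\times\Id$. The vertical parts of $E^s$ and $E^u$ in $T\Oc$ are the subbundles $V^+$ and $V^-$ of Section~\ref{Smodels}. This holds at $o$ by Theorem~\ref{Trank}, and everywhere by $L\ltimes V$-invariance.

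The group $C\ltimes U$ preserves the fiber through $o$, as well as $E^s$ and $E^u$. So its linear action on $V$ preserves the subspaces $V^+$ and $V^-$. Since $\fc+\fu$ is an ideal, its image in $\End V$ is an $\fl$-submodule. By Proposition~\ref{Pspin}(2), the linear action of $C\ltimes U$ commutes with $\rho(L)$.

If $\dim\HH\ge3$, then $L$ is a linear double cover of $L^*$. Selberg's lemma lets us pass to a finite cover for which $\Gamma_0$ lifts isomorphically to $L$. If $\dim\HH=2$, then already $L=L^*$. For $\gamma\in\Gamma$ with image $\bar\gamma\in\Gamma_0\subset L$ put
\[
\sigma(\bar\gamma)=\rho(\bar\gamma)^{-1}\Ad(\gamma)|_V.
\]
This depends only on $\bar\gamma$ because $\Lambda\subset V$. It is the linear action of an element of $C\ltimes U$, up to a factor $\rho(z)$ with $z$ central in $L$. So it commutes with $\rho(L)$, and $\sigma$ is therefore a homomorphism.

Now \eqref{eqG} has the form \eqref{eqaction}, so $X_0$ generates a twisted extension. This Anosov flow contracts $V^+$ in positive time and $V^-$ in negative time, because these invariant subbundles are transverse to the flow and lie in the weak stable and weak unstable subbundles. By Proposition~\ref{Pdom}, $\sigma$ is dominated.

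Finally, consider the metric case. At $o$ the metric is invariant under $Y$, whose eigenvalues are integers on $T\Oc_\BB$ and lie in $\frac12+\Z$ on $V$. So the two factors are orthogonal at $o$, and everywhere by $L\ltimes V$-invariance. The metric is nondegenerate, so $T\Oc_\BB$ is exactly the orthogonal complement of the vertical bundle. Hence $G$ preserves it. By \eqref{eqG} this means that every $c_g$ is constant.\qed

\end{document}
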